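\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Bi-Lipschitz Coordinates from Energy Packets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct bi-Lipschitz coordinates under scale-invariant integral bounds
in every dimension. Following Zhang's use of Parker--Wolfson
renormalization, we attach an energy packet to each center and scale, and
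we build the coordinates from linear maps centered at the packet
barycenters. If $u$ is the logarithmic potential of a finite signed measure
on $\R^n$, we prove that $e^{nu}$ is comparable to a quasiconformal Jacobian
exactly when the total signed mass and all atoms are less than one. The
bounds are uniform when the positive mass stays below one and the negative
mass stays bounded. This replaces the smallness assumption of Bonk,
Heinonen and Saksman by the sharp threshold, and gives a Bonk--Lang theorem
for $Q$-curvature. Any function in a critical Sobolev space may be added to
$u$. The same construction gives almost isometric charts on
$n$-dimensional submanifolds whose second fundamental form is small in
$L^n$. In particular, graphs of $W^{2,n}$ functions are Lipschitz
manifolds, as Toro proved for $n=2$.
\end{abstract}

\section{Introduction}

On a surface, integral bounds on curvature control the metric up to a
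bi-Lipschitz change of coordinates. Toro proved this for surfaces with
square-integrable second fundamental form \cite{Toro94}; see also
\cite{MS95,Fu98}. Bonk and Lang found the sharp intrinsic statement. A
complete metric on the plane, with positive curvature of total mass below
$2\pi$ and negative curvature of finite mass, is bi-Lipschitz to the
Euclidean plane, with a constant determined by the two masses \cite{BL03}.
Do these theorems have counterparts in dimension $n\ge3$?

For a conformal metric $e^{2u}|dx|^2$ on $\R^n$, one looks for a
quasiconformal homeomorphism $F:\R^n\to\R^n$ with
\begin{equation}\label{eq:realize}
 C^{-1}e^{u(x)}|\xi|\le|DF(x)\xi|\le Ce^{u(x)}|\xi|
 \qquad\text{for a.e. }x\text{ and all }\xi .
\end{equation}
We then say that $F$ \emph{realizes} $e^u$ with constant $C$. Such a map
exists precisely when $e^{nu}$ is comparable to a quasiconformal Jacobian.
Deciding when this happens is the quasiconformal Jacobian problem of David
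and Semmes \cite{DS90}. Their necessary condition, strong $A_\infty$, is
not sufficient \cite{Semmes96,Laakso02}.

The analogue of finite total curvature is that $u$ be the Green potential
\begin{equation}\label{eq:potential}
 L\mu(x):=\int_{\R^n}\log\frac{1+|y|}{|x-y|}\,d\mu(y)
\end{equation}
of a finite signed measure. Bonk, Heinonen and Saksman realized $e^{L\mu}$
when the total variation $\|\mu\|$ is below a small dimensional constant
\cite{BHS08}. This left open whether the planar condition $\mu^+(\R^n)<1$
suffices for $n\ge3$, with a constant depending only on the masses. Wang
treated smooth metrics with constants depending on the metric
\cite{Wang12}, and later obtained uniform strong $A_\infty$ and
isoperimetric bounds in the sharp range \cite{Wang15}. For $u$ in a
critical Sobolev space, such as $W^{1,n}$, realization was known in the
plane and the strong $A_\infty$ property in all dimensions \cite{BHS04}.

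For an $n$-dimensional submanifold, the scale-invariant quantity is the
$L^n$ norm of the second fundamental form $\II$. Small oscillation of the
tangent planes gives bi-H\"older parametrizations \cite{Semmes91}. The
bi-Lipschitz criteria of \cite{Toro95,DT12} ask for square-summable
flatness, which $\II\in L^n$ does not provide when $n\ge3$. Martino and
Rivi\`ere construct coordinates in even dimensions under the stronger
assumption that $\II$ is small in $W^{n/2-1,2}$ \cite{MR25}. To our
knowledge, the case $\II\in L^n$ has remained open for $n\ge3$.

We answer both questions affirmatively. The idea comes from Zhang's
Green--potential heat flow \cite{Zhang26}, which builds on
Parker--Wolfson renormalization \cite{PW93}. There, each center and scale
carries a normalized piece of the energy measure, called a packet. The
packets with definite mass and spread have total weight bounded by the
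energy \cite[Lemma~2.3]{Zhang26}, and their barycenters are used to build a
conformal factor. We use packets in the opposite direction, to remove a
given conformal factor. At each scale we dilate about the packet
barycenter. The error is bounded by the spread times a power of the mass,
and this product is integrable over all scales.

Section~2 defines the packets and uses them to construct approximate
primitives. Section~3 realizes the part of a conformal factor that lies
below the concentration scale. Section~4 treats the remaining part and
proves that $e^{L\mu+v}$, with $v$ in a critical Sobolev space, can be
realized if and only if $\mu(\R^n)<1$ and $\mu(\{x\})<1$ for all $x$. The
constant is uniform for $\mu^+(\R^n)\le\alpha<1$ and bounded norms
(Theorem~\ref{thm:sharp}). Section~5 shows that $\|\II\|_{L^n}\le\delta$
yields $(1+C\delta)$-bi-Lipschitz charts in every dimension and codimension
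(Theorem~\ref{thm:charts}). We end with a radial example at the threshold.

\section{Energy Packets and Approximate Primitives}

Throughout, $n\ge2$. We write $B(x,t)$ for an open ball, $u_B$ for the mean
of $u$ on $B$, and
\[
 \osc(u;B):=\fint_B|u-u_B| .
\]
Linear maps carry the operator norm. The notation $a\approx b$ means
$C^{-1}a\le b\le Ca$. Fix a smooth nonincreasing cutoff $\chi$ with
$\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$.

Let $(Z,d)$ be a connected Riemannian manifold and let $\sigma$ be a Borel
probability measure on $Z$. It plays the role of the normalized energy. For
$x\in Z$ and $t>0$, set
\[
 k_t(x,y):=\frac{t}{t+d(x,y)},\qquad
 M(x,t):=\int_Zk_t(x,y)\,d\sigma(y),\qquad
 d\eta_{x,t}:=\frac{k_t(x,\cdot)}{M(x,t)}\,d\sigma .
\]
We call $\eta_{x,t}$ the packet at $(x,t)$ and $M(x,t)$ its mass. The mass
lies in $(0,1]$ and is nondecreasing in $t$. For $s\ge t$, the
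corresponding inequalities for $k_t$ give
\begin{equation}\label{eq:mass}
\begin{gathered}
 M(x,s)\le\frac stM(x,t),\qquad
 M(x',t)\le\Bigl(1+\frac{d(x,x')}t\Bigr)M(x,t),\\
 \sigma(B(x,s))\le\Bigl(1+\frac st\Bigr)M(x,t).
\end{gathered}
\end{equation}
Given a $1$-Lipschitz map $\Psi:Z\to\R^N$, define the spread and the
recentered position by
\[
 \rho(x,t):=\int_Z(1-k_t)\,d\eta_{x,t},\qquad
 Y(x,t):=\int_Zk_t(x,y)\bigl(\Psi(x)-\Psi(y)\bigr)\,d\eta_{x,t}(y).
\]
Thus $Y=(1-\rho)(\Psi(x)-b)$, where $b$ is the barycenter of $\Psi$ for the
weight $k_t^2\,d\sigma$. The spread is measured from $x$ rather than from
$b$. With this choice, the bound on the total packet weight holds at each
point separately.

\begin{lemma}\label{lem:weight}
For $0<\theta\le1$ and every $x\in Z$,
\begin{equation}\label{eq:weight}
 \int_0^\infty M(x,t)^\theta\rho(x,t)\,\frac{dt}t\le\frac1\theta .
\end{equation}
For each $t$, the map $Y(\cdot,t)$ is locally Lipschitz, and
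\begin{equation}\label{eq:Y}
 |Y|\le t\rho,\qquad |D_xY-D\Psi|\le4\rho\quad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Since $t\partial_tk_t=k_t(1-k_t)$, we have $t\partial_tM=\rho M$. The
integrand in \eqref{eq:weight} is therefore
$\theta^{-1}\partial_t(M^\theta)\,dt$, and $0<M\le1$.

The identity $k_t\,d=t(1-k_t)$ gives $|Y|\le t\rho$. The function
$k_t^2(\Psi(x)-\Psi(y))$ is bounded and Lipschitz in $x$, uniformly in $y$.
By Fubini's theorem we may take weak derivatives under the integral:
\[
 D_xY=(1-\rho)D\Psi
 +\frac2M\int_Zk_t\,\bigl(\Psi(x)-\Psi(y)\bigr)\otimes D_xk_t\,d\sigma(y)
 -Y\otimes\frac{D_xM}M .
\]
Here $|D_xk_t|\le k_t/t$, and hence $|D_xM|\le M/t$. The last two terms are
at most $2\rho$ and $\rho$ in norm.
\end{proof}

\begin{proposition}\label{prop:primitive}
Let $\mathcal U\subset Z$ be open and $0<t_0<T<\infty$. Let
$q:\mathcal U\times[t_0,T]\to\R^{m\times N}$ be continuous and locally
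Lipschitz in $x$, with
\[
 |q|+t|D_xq|\le AM(x,t)^\theta\quad\text{a.e.}
\]
Then $V:=\int_{t_0}^TqY\,dt/t$ is locally Lipschitz, and
\[
 \Bigl|DV-\Bigl(\int_{t_0}^Tq\,\frac{dt}t\Bigr)D\Psi\Bigr|
 \le\frac{4A}\theta\qquad\text{a.e. on }\mathcal U .
\]
\end{proposition}

\begin{proof}
The difference equals
$\int_{t_0}^T\bigl[q(D_xY-D\Psi)+(D_xq)Y\bigr]dt/t$. By \eqref{eq:Y}, the
bracket is at most $4AM^\theta\rho$ in norm. Apply \eqref{eq:weight}.
\end{proof}

\begin{remark}
Take $Z=\R^n$, $\Psi=\id$, $\sigma$ proportional to $|\nabla u|^ndx$, and
$q=-t\partial_tu_t$, where $u_t$ is a mollification of $u$. The proposition
then expresses $u\,dx^i$ as an exact form plus a bounded form. For critical
Sobolev functions this conclusion is known from the work of Bourgain and
Brezis \cite{BB07} and Van Schaftingen \cite{VS04}. We shall need the
explicit formula, which can be cut off at a variable scale and also applies
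on a curved space.
\end{remark}

From now until Section~5, $Z=\R^n$ and $\Psi=\id$. We call
$u\in L^1_{\rm loc}(\R^n)$ \emph{$(A,\theta)$-controlled}, with
$0<\theta\le1$, if there is a probability measure $\sigma$ such that
\begin{equation}\label{eq:controlled}
 \osc(u;B(x,t))\le AM(x,t)^\theta\qquad(x\in\R^n,\ t>0).
\end{equation}
For $n<p<\infty$, put
\[
 [v]_p:=\Bigl(\iint_{\R^n\times\R^n}
 \frac{|v(x)-v(y)|^p}{|x-y|^{2n}}\,dx\,dy\Bigr)^{1/p}.
\]
This is the seminorm of $W^{n/p,p}$. The Sobolev embedding theorem gives
$[v]_p\le C\|\nabla v\|_{L^n}$. For large $p$, the seminorm is also bounded
by the norm of the Bessel potential space $H^{s,n/s}$, $0<s<n$. Thus one
family of seminorms covers all these critical spaces.

\begin{lemma}\label{lem:examples}
If $\|\mu\|+[v]_p\le\Lambda$, then $L\mu+v$ is
$(C\Lambda,1/p)$-controlled, with $C=C(n)$.
\end{lemma}

\begin{proof}
The function $\log|\cdot-y|$ has bounded mean oscillation, and its gradient
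has length $|\cdot-y|^{-1}$. Its mean oscillation on $B(x,t)$ is therefore
at most $Ck_t(x,y)$. Hence
$\osc(L\mu;B(x,t))\le C\int k_t(x,\cdot)\,d|\mu|$. By Jensen's inequality,
\[
 \osc(v;B)\le C\,m(B)^{1/p},\qquad
 dm(x):=\Bigl(\int\frac{|v(x)-v(y)|^p}{|x-y|^{2n}}\,dy\Bigr)dx .
\]
Let $\sigma$ be the average of $|\mu|/\|\mu\|$ and $m/[v]_p^p$, with any
probability measure in place of an undefined quotient. Now use
\eqref{eq:mass} and $M\le M^{1/p}$.
\end{proof}

\section{Realization below the Concentration Scale}

\begin{theorem}\label{thm:fine}
Let $u$ be $(A,\theta)$-controlled. There are
$\varepsilon=\varepsilon(n,A,\theta)\in(0,\frac14]$, a nonempty set
$S\subset\R^n$ of at most $\varepsilon^{-n}$ points, and a quasiconformal
homeomorphism $f$ of $\R^n$ with the following property. If
\begin{equation}\label{eq:rw}
 r(x):=\varepsilon\dist(x,S),\qquad
 w(x):=u(x)-u_{B(x,r(x))}\quad(x\notin S),
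\end{equation}
then
\begin{equation}\label{eq:fine}
 |Df-e^wI|\le\tfrac14e^w\quad\text{a.e.},\qquad |f-\id|\le\tfrac14r .
\end{equation}
\end{theorem}

A homeomorphism $f$ of $\R^n$ is $K$-quasiconformal if
$f\in W^{1,n}_{\rm loc}$ and $|Df|^n\le KJ_f$ a.e. We use the following
classical facts \cite{Vaisala71,Heinonen01,Gehring73}. Quasiconformal maps
form a group, preserve null sets, and obey the chain rule and the change of
variables formula. Points are removable for quasiconformality. A locally
bounded sequence of $K$-quasiconformal maps has a locally uniformly
convergent subsequence, whose limit is constant or $K$-quasiconformal.
Finally, there are $C$, $\kappa\in(0,1]$ and $p_0>1$, depending only on $n$
and $K$, such that
\begin{align}
 |f(y)-f(x)|&\le C\Bigl(1+\frac{|y-x|}{|x'-x|}\Bigr)^{1/\kappa}|f(x')-f(x)|
 &&(x'\ne x),\label{eq:qs}\\
 \Bigl(\fint_BJ_f^{p_0}\Bigr)^{1/p_0}&\le C\fint_BJ_f
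 &&\text{for every ball }B.\label{eq:gehring}
\end{align}
In this section, $C$ depends only on $n$.

\subsection{The concentration set and the linearized problem}

Let $\varepsilon^{-1}\ge4$ be an integer. For each coordinate axis, let
$T_i\subset\R$ consist of the quantiles of orders
$\varepsilon,2\varepsilon,\ldots,1-\varepsilon$ of the $i$th marginal of
$\sigma$. Each component of $\R\setminus T_i$ has marginal measure at most
$\varepsilon$. Set $S:=T_1\times\dots\times T_n$. If an open coordinate cube
misses $S$, then one of its sides misses the corresponding $T_i$, so the
cube has $\sigma$-measure at most $\varepsilon$. In particular
$\sigma\bigl(B(x,\dist(x,S)/\sqrt n)\bigr)\le\varepsilon$. With $r$ as in
\eqref{eq:rw}, it follows that
\begin{equation}\label{eq:small}
 M(x,r(x))\le(1+\sqrt n)\varepsilon\qquad(x\notin S).
\end{equation}
The function $r$ is $\frac14$-Lipschitz.

\begin{lemma}\label{lem:linear}
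Let $u$ be bounded and satisfy \eqref{eq:controlled}. Let $f$ be a
$2^n$-quasiconformal homeomorphism of $\R^n$ with $|f-\id|\le r$. Then there
is a Lipschitz map $V:\R^n\to\R^n$ such that
\[
 |(DV)\circ f-wI|\le\delta\quad\text{a.e.},\qquad |V\circ f|\le\delta r,
 \qquad \delta:=C_0(n)\,A\,\theta^{-1}\varepsilon^{\theta/2}.
\]
\end{lemma}

\begin{proof}
Put $U=u\circ f^{-1}$. Let $M'$ and $Y'$ be the packet quantities of the
image measure $f_\#\sigma$. Note that $f$ fixes each point of $S$.

\medskip\noindent\emph{Step 1: transport of the oscillation bound.}
We follow Reimann's proof of the quasiconformal invariance of BMO
\cite{Reimann74}. Let $B=B(x,t)$. By \eqref{eq:mass} and
\eqref{eq:controlled}, the mean oscillation of $u$ is at most
$CAM(x,t)^\theta$ on every subcube of the cube circumscribed about $B$.
H\"older's inequality, \eqref{eq:gehring} and the John--Nirenberg inequality
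give
\begin{equation}\label{eq:transport}
 \fint_{f(B)}|U-u_B|
 =\frac{\int_B|u-u_B|J_f}{\int_BJ_f}\le CAM(x,t)^\theta .
\end{equation}

Fix $x\notin S$ and put $z=f(x)$, so that
$\frac34r(x)\le r(z)\le\frac54r(x)$. For every $y$,
\[
 \bigl||f(y)-z|-|y-x|\bigr|\le r(x)+r(y)\le2r(x)+\tfrac14|y-x| .
\]
Consequently,
\begin{equation}\label{eq:inclusions}
 \overline{B(z,r(z))}\subset f\bigl(B(x,5r(x))\bigr)\subset B(z,9r(x)).
\end{equation}
For $0<s\le r(z)$, let $t$ be the maximum of $|x'-x|$ over the points with
$|f(x')-z|\le s$. Then $t\le5r(x)$, so $M(x,t)\le C\varepsilon$ by
\eqref{eq:mass} and \eqref{eq:small}. Applying \eqref{eq:qs} at a maximizing
point gives
\[
 1+\frac{|f(y)-z|}s\le C\Bigl(1+\frac{|y-x|}t\Bigr)^{1/\kappa}.
\]
Hence $B(z,s)\subset f(B(x,t))\subset B(z,Cs)$ and
$k_t(x,y)\le Ck_s(z,f(y))^\kappa$. By Jensen's inequality,
$M(x,t)\le CM'(z,s)^\kappa$. Insert the geometric mean of the two bounds for
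$M(x,t)$ into \eqref{eq:transport}. We obtain
\begin{equation}\label{eq:oscU}
 \osc(U;B(z,s))\le CA\varepsilon^{\theta/2}M'(z,s)^{\kappa\theta/2}
 \qquad(0<s\le r(z)).
\end{equation}

\medskip\noindent\emph{Step 2: the vector field.}
Let $U_s$ be the convolution of $U$ with a standard mollifier supported in
$B(0,s)$. For $z\notin S$, define
\[
 q(z,s):=-\chi\Bigl(\frac s{r(z)}\Bigr)s\partial_sU_s(z),\qquad
 V(z):=\int_0^\infty q(z,s)Y'(z,s)\,\frac{ds}s .
\]
Derivatives of the mollifier have integral zero, and
$s|\nabla_z\chi(s/r(z))|\le C$. Thus
$|q|+s|\nabla q|\le C\osc(U;B(z,s))$, while $q=0$ for $s\ge r(z)$. Since
$|Y'|\le s$, the integral converges uniformly at $s=0$, and
\eqref{eq:oscU} gives $|V|\le CA\varepsilon^{\theta/2}r$.

For $t_0<r(z)/2$, integration by parts gives
\[
 \int_{t_0}^\infty q\,\frac{ds}s=U_{t_0}(z)-\overline U(z),
\]
where $\overline U(z)$ is an average of the values $U_s(z)$ with
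$r(z)/2\le s\le r(z)$. Apply Proposition~\ref{prop:primitive} to $qI$ on
relatively compact open subsets of $\R^n\setminus S$, with the bound
\eqref{eq:oscU}, and let $t_0\downarrow0$. Since $U_{t_0}\to U$ in
$L^1_{\rm loc}$, we find
\[
 |DV-(U-\overline U)I|\le CA\theta^{-1}\varepsilon^{\theta/2}
 \quad\text{a.e.}
\]
As $U$ is bounded, the extension of $V$ by zero on $S$ is Lipschitz.
Finally, apply \eqref{eq:transport} and \eqref{eq:controlled} to the ball
$B(x,5r(x))$. Together with \eqref{eq:inclusions} and \eqref{eq:small}, this
gives
\[
 |\overline U(f(x))-u_{B(x,r(x))}|\le CA\varepsilon^\theta .
\]
The lemma follows, because $r(f(x))\le\frac54r(x)$.
\end{proof}

\subsection{Proof of the realization theorem}

We compose many maps close to the identity, and transport the data before
each step. This is a variant of the scheme in \cite{BHS08}, with the packet
field in place of the vector fields used there.

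\begin{proof}[Proof of Theorem~\ref{thm:fine}]
Choose $\varepsilon$ so that
$2C_0A\theta^{-1}\varepsilon^{\theta/2}\le\frac1{20}$.

\medskip\noindent\emph{Step 1: bounded functions.}
Suppose that $u$ is bounded and satisfies \eqref{eq:controlled} with $2A$ in
place of $A$. Then $w$ is bounded. Choose $h>0$, with $h^{-1}$ an integer,
so small that
\[
 |e^{hw}-1-hw|\le\frac h{20},\qquad e^{-hw}\le2 .
\]
Starting from $f_0=\id$, we construct Lipschitz maps $f_j$,
$0\le j\le h^{-1}$, with
\begin{equation}\label{eq:induction}
 |Df_j-e^{jhw}I|\le\frac{jh}4e^{jhw},\qquad |f_j-\id|\le\frac{jh}4r .
\end{equation}
Assume \eqref{eq:induction} for some $j$. The symmetric part of $Df_j$ is
bounded below by a positive constant $c$, so
$\langle f_j(x)-f_j(y),x-y\rangle\ge c|x-y|^2$. Thus $f_j$ is a
bi-Lipschitz homeomorphism onto $\R^n$. The ratio of its singular values is
at most $5/3$, so it is $2^n$-quasiconformal.

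If $jh<1$, let $V_j$ be given by Lemma~\ref{lem:linear}, with
$\delta\le\frac1{20}$, and set $f_{j+1}:=f_j+hV_j\circ f_j$. Then
\[
 Df_{j+1}=(e^{hw}I+R_j)Df_j,\qquad |R_j|\le\frac h{10}.
\]
Since $|Df_j|\le\frac54e^{jhw}\le\frac52e^{(j+1)hw}$, the first inequality
in \eqref{eq:induction} holds for $j+1$. The second follows from
$|V_j\circ f_j|\le r/20$. The last map satisfies \eqref{eq:fine}.

\medskip\noindent\emph{Step 2: passage to the limit.}
The truncations $u^{(l)}=\max\{-l,\min\{u,l\}\}$ satisfy
\eqref{eq:controlled} with $2A$ and the same $\sigma$. Let $w^{(l)}$ and
$f^{(l)}$ be the corresponding functions and maps; $S$ and $r$ do not depend
on $l$. A subsequence of $f^{(l)}$ converges locally uniformly to a map $f$
with $|f-\id|\le r/4$. This map is nonconstant, hence quasiconformal. On
every ball $B$,
\[
 \int_Be^{nw^{(l)}}\le(4/3)^n|f^{(l)}(B)|
\]
is bounded in $l$. Since $w^{(l)}\to w$ a.e., we have
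$e^{w^{(l)}}\to e^w$ in $L^1_{\rm loc}$. Also $Df^{(l)}\rightharpoonup Df$
in $L^n_{\rm loc}$. The first inequality in \eqref{eq:fine} passes to the
limit by convexity of the norm.
\end{proof}

\section{Quasiconformal Jacobians and the Sharp Threshold}

It remains to realize the part of $e^u$ above the scale $r$. This part is
singular only at the finitely many points of $S$, and radial stretchings
remove those points one at a time. The only hypothesis needed is doubling.

A measure $\nu$ is doubling with constant $C_d$ if
$0<\nu(2B)\le C_d\,\nu(B)<\infty$ for every ball $B$.

\begin{theorem}\label{thm:doubling}
Let $u$ be $(A,\theta)$-controlled. Then $e^u$ can be realized if and only
if $\nu=e^{nu}dx$ is doubling. In that case the constant in
\eqref{eq:realize} can be chosen to depend only on $n$, $A$, $\theta$ and
$C_d$.
\end{theorem}

\subsection{Removal of the concentration points}

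Let $\nu=e^{nu}dx$ be doubling, and put
\[
 \lambda(x,t):=\Bigl(\frac{\nu(B(x,t))}{|B(x,t)|}\Bigr)^{1/n},\qquad
 \lambda_S(x):=\lambda\bigl(x,\dist(x,S)\bigr).
\]
Doubling gives $\lambda(x,t)\approx\lambda(x',t')$ whenever $t\approx t'$
and $|x-x'|\le Ct$. The annulus $B(y,3t)\setminus B(y,t)$ contains a ball of
radius $t$, so $\nu(B(y,3t))\ge(1+c)\nu(B(y,t))$. By iteration there is
$\gamma=\gamma(n,C_d)>0$ with
\begin{equation}\label{eq:reverse}
 s\lambda(y,s)\le C(s/t)^\gamma\,t\lambda(y,t)\qquad(0<s\le t).
\end{equation}

\begin{lemma}\label{lem:coarse}
For every nonempty finite set $S$, the function $\lambda_S$ can be realized
with a constant depending only on $n$, $C_d$ and $\#S$.
\end{lemma}

\begin{proof}
Fix $y\in S$ and set $R(t):=\int_0^t\lambda(y,s)\,ds$. Doubling and
\eqref{eq:reverse} give $R(t)\approx t\lambda(y,t)$ and $R(t)\to\infty$ as
$t\to\infty$. The radial homeomorphism
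\[
 x\longmapsto y+R(|x-y|)\frac{x-y}{|x-y|}
\]
has singular values $R'(t)$ and $R(t)/t$ at $|x-y|=t$. Both are comparable
to $\lambda(y,t)\approx\lambda(x,t)$. This proves the lemma for $S=\{y\}$.

Otherwise let $S'=S\setminus\{y\}$ and $b=\frac12\dist(y,S')$. By induction,
some $g'$ realizes $\lambda_{S'}$. Outside $B(y,b)$ we have
$\dist(x,S)\le\dist(x,S')\le3\dist(x,S)$, so $\lambda_{S'}\approx\lambda_S$.
Inside $B(y,b)$ we have
\[
 \lambda_{S'}(x)\approx\lambda(y,b),\qquad
 \lambda_S(x)\approx\lambda(y,|x-y|).
\]
Let $H$ be the identity outside this ball, and the radial map with profile
$bR(t)/R(b)$ inside it. Then $H$ is quasiconformal and preserves the ball.
Its singular values there are comparable to $\lambda_S/\lambda(y,b)$. By the
chain rule, $g'\circ H$ realizes $\lambda_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:doubling}]
If $F$ realizes $e^u$, then $\nu(B)\approx|F(B)|$, and $\nu$ is doubling by
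\eqref{eq:qs}.

Conversely, take $S$, $r$, $w$ and $f$ from Theorem~\ref{thm:fine}. Fix
$x\notin S$ and let $B=B(x,r(x))$. On $\overline B$ we have
$|f-\id|\le\frac5{16}r(x)$. A degree argument gives
$\frac12B\subset f(B)\subset2B$, and therefore
\[
 \fint_Be^{nw}\approx\frac{|f(B)|}{|B|}\approx1 .
\]
For $x'\in B$, the ball $B(x',r(x'))$ lies in $3B$ and has radius at least
$\frac34r(x)$. Hence $|w-(u-u_B)|\le CA$ on $B$, by \eqref{eq:controlled}.
It follows that
\[
 e^{u(x)-w(x)}=e^{u_B}\approx\lambda(x,r(x))\approx\lambda_S(x)
 \approx\lambda_S(f(x)).
\]
Let $g$ realize $\lambda_S$. The singular values of $D(g\circ f)$ are then
comparable to $(\lambda_S\circ f)e^w\approx e^u$. All constants depend only
on $n$, $A$, $\theta$ and $C_d$, because $\#S\le\varepsilon^{-n}$.
\end{proof}

\subsection{Logarithmic potentials and \texorpdfstring{$Q$}{Q}-curvature}

\begin{theorem}[The sharp threshold]\label{thm:sharp}
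Let $u=L\mu+v$, where $\mu$ is a finite signed measure on $\R^n$,
$n<p<\infty$, and $\|\mu\|+[v]_p\le\Lambda$.
\begin{enumerate}
\item If $\mu^+(\R^n)\le\alpha<1$, then $e^u$ can be realized with a
constant depending only on $n$, $p$, $\alpha$ and $\Lambda$.
\item In general, $e^u$ can be realized if and only if
\begin{equation}\label{eq:criterion}
 \mu(\R^n)<1\qquad\text{and}\qquad
 \mu(\{x\})<1\quad\text{for every }x\in\R^n .
\end{equation}
\end{enumerate}
\end{theorem}

By Lemma~\ref{lem:examples} and Theorem~\ref{thm:doubling}, we only have to
decide when $\nu=e^{nu}dx$ is doubling. The following estimate combines the
usual proofs of exponential integrability for potentials and for critical
Sobolev functions.

\begin{lemma}\label{lem:exp}
If $\mu^+(2B)\le\alpha<1$, then
$\nu(B)\le C\nu(\frac12B)<\infty$, with $C=C(n,p,\alpha,\Lambda)$.
\end{lemma}

\begin{proof}
Let $Q_0$ be the cube circumscribed about $B$, and let $\mathcal D_j$ be its
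dyadic subcubes of generation $j$. Put
$b_j^p=\sum_{Q\in\mathcal D_j}\osc(v;Q)^p$. The sum of $|Q|^{-2}$ over the
dyadic cubes containing both $x$ and $y$ is at most $C|x-y|^{-2n}$. Jensen's
inequality therefore gives
\begin{equation}\label{eq:lp}
 \sum_jb_j^p\le C[v]_p^p .
\end{equation}
Moreover, $|v(x)-v_{Q_0}|\le2^n\sum_{Q\ni x}\osc(v;Q)$ a.e. For $l\ge p$,
the inequalities of Minkowski and H\"older yield
\[
 \Bigl(\fint_{Q_0}|v-v_{Q_0}|^l\Bigr)^{1/l}
 \le2^n\sum_j2^{-jn/l}b_j\le C\Lambda\,l^{1-1/p}.
\]
Summing the exponential series, we obtain
\begin{equation}\label{eq:expv}
 \fint_Be^{c|v-v_B|}\le C(n,p,\Lambda,c)\qquad\text{for every }c>0 .
\end{equation}

Let $t$ be the radius of $B$, and set
$u_\pm(x)=\int_{2B}\log(3t/|x-y|)\,d\mu^\pm(y)$. On $B$, these functions are
nonnegative with means at most $C\Lambda$, and $L\mu-u_++u_-$ has gradient
at most $\Lambda/t$. Hence
\[
 u-u_B\le u_++|v-v_B|+C\Lambda\qquad\text{on }B .
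\]
Choose $\beta>1$ with $\alpha\beta<1$. If $\mu^+(2B)>0$, Jensen's inequality
gives
\[
 e^{n\beta u_+(x)}\le\frac1{\mu^+(2B)}
 \int_{2B}\Bigl(\frac{3t}{|x-y|}\Bigr)^{n\alpha\beta}d\mu^+(y).
\]
So $\fint_Be^{n\beta u_+}\le C$, which is also true when $\mu^+(2B)=0$.
H\"older's inequality and \eqref{eq:expv} now give
$\nu(B)\le C|B|e^{nu_B}$. Finally $|u_B-u_{B/2}|\le C\Lambda$, and
$|\frac12B|e^{nu_{B/2}}\le\nu(\frac12B)$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The first assertion follows from Lemma~\ref{lem:exp}, applied to every ball.

\medskip\noindent\emph{Sufficiency of \eqref{eq:criterion}.}
The largest atom of the finite measure $\mu^+$ is less than one. By
tightness and compactness, there are $t_0>0$ and $\alpha<1$ with
$\mu^+(B(x,2t_0))\le\alpha$ for all $x$. Thus $\nu$ is locally finite, and
$\nu(B)\le C\nu(\frac12B)$ for balls of radius at most $t_0$.

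For a large ball $B_0$ centered at the origin, the measure
\[
 \widetilde\mu:=\mu(B_0)\delta_0+\mu|_{\R^n\setminus B_0}
\]
satisfies $\widetilde\mu^+(\R^n)<1$. By Lemma~\ref{lem:exp},
$\widetilde\nu=e^{n(L\widetilde\mu+v)}dx$ is doubling. Outside $2B_0$ the
difference $L\mu-L\widetilde\mu$ is bounded, so $\nu\approx\widetilde\nu$
there. Both measures are finite on $2B_0$. Both are bounded below on the
balls of radius at least $t_0/2$ that meet $2B_0$. Hence
$\nu(B)\approx\widetilde\nu(B)$ for all balls of radius at least $t_0/2$,
and $\nu$ is doubling.

\medskip\noindent\emph{Necessity of \eqref{eq:criterion}.}
If $e^u$ is realized, then $e^{nu}$ satisfies a reverse H\"older inequality,
by \eqref{eq:gehring}. It is thus an $A_\infty$ weight, and its arithmetic
and geometric means on balls are comparable \cite{Hruscev84}. That is,
$\log\lambda(x,t)=u_{B(x,t)}+O(1)$.

The mean of $\log|\cdot-y|$ on $B(x,t)$ equals $\log t+\Gamma(|x-y|/t)$,
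where $\Gamma\in C^1([0,\infty))$ and $s\Gamma'(s)\to1$ as $s\to\infty$.
Therefore
\[
 t\partial_t(L\mu)_{B(x,t)}
 =-\int\bigl(1-s\Gamma'(s)\bigr)\big|_{s=|x-y|/t}\,d\mu(y).
\]
By dominated convergence, this tends to $-\mu(\{x\})$ as $t\to0$ and to
$-\mu(\R^n)$ as $t\to\infty$. The proof of \eqref{eq:lp} also gives
$\sum_{j\in\mathbb Z}\osc(v;B(x,2^j))^p<\infty$, so
$v_{B(x,t)}=o(|\log t|)$ in both limits. Consequently,
\[
 \frac{\log\bigl(t\lambda(x,t)\bigr)}{\log t}\longrightarrow
 \begin{cases}1-\mu(\{x\}),&t\to0,\\ 1-\mu(\R^n),&t\to\infty.\end{cases}
\]
By \eqref{eq:reverse}, both limits are at least $\gamma>0$.
\end{proof}

Taking $\mu=0$ shows that $e^{nv}$ is comparable to a quasiconformal
Jacobian whenever $\nabla v\in L^n(\R^n)$, with constants depending only on
$n$ and $\|\nabla v\|_{L^n}$.

Now let $n$ be even. The $Q$-curvature of a smooth metric $g=e^{2u}|dx|^2$
is given by $(-\Delta)^{n/2}u=Q_ge^{nu}$. Put $c_n=\frac12(n-1)!\,|S^n|$,
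so that $c_2=2\pi$ and $c_4=8\pi^2$. The metric is called normal if
$\mu=c_n^{-1}Q_g\,dV_g$ is finite and $u-L\mu$ is constant.

\begin{corollary}\label{cor:Q}
Let $g$ be a normal metric on $\R^n$ with
\[
 \int Q_g^+\,dV_g\le\alpha c_n,\quad\alpha<1,\qquad
 \int|Q_g|\,dV_g\le\Lambda c_n .
\]
Then $(\R^n,g)$ is bi-Lipschitz equivalent to Euclidean space, with a
constant depending only on $n$, $\alpha$ and $\Lambda$.
\end{corollary}

\begin{proof}
After a dilation of the target, Theorem~\ref{thm:sharp} gives a map $F$
satisfying \eqref{eq:realize}. Since $u$ is continuous, $F$ and $F^{-1}$ are
locally Lipschitz. As maps between $(\R^n,g)$ and Euclidean space, their
differentials have norm at most $C$. Hence both are $C$-Lipschitz for the
length distances.
\end{proof}

\section{Bi-Lipschitz Charts on Submanifolds}

We now apply Proposition~\ref{prop:primitive} on a submanifold, with
$\sigma$ proportional to $|\II|^n$. It turns an orthonormal coframe into an
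exact one at the cost of a uniformly small error. The passage from almost
closed coframes to coordinates is in the spirit of Heinonen and Sullivan
\cite{HS02}.

Let $\Psi:\Sigma\to\R^N$ be a smooth immersion of a connected $n$-manifold
without boundary. Distances $d$ and balls $B(x,t)$ refer to the induced
metric, so $\Psi$ is $1$-Lipschitz. Write $\mathbb B_t$ for the ball of
radius $t$ about $0$ in $\R^n$. Constants in this section depend only on $n$
and $N$.

\begin{theorem}[Almost isometric charts]\label{thm:charts}
There are $\delta_0,C>0$ with the following property. Suppose that
$B(x_0,R)$ has compact closure and
\[
 \|\II\|_{L^n(B(x_0,R))}\le\delta,\qquad0<\delta\le\delta_0 .
\]
Then there is a smooth map $G:\mathbb B_{R/100}\to\Sigma$, with $G(0)=x_0$
and image containing $B(x_0,R/200)$, such that
\begin{equation}\label{eq:chart}
 (1-C\delta)|\xi-\xi'|\le|\Psi(G(\xi))-\Psi(G(\xi'))|
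 \le d(G(\xi),G(\xi'))\le(1+C\delta)|\xi-\xi'| .
\end{equation}
\end{theorem}

No volume bound or Poincar\'e inequality is assumed. We obtain both from
charts at a smaller scale, and then improve those charts.

\subsection{Improvement of charts}

A \emph{rough chart of radius $t$ at $x$} is a smooth map
$G:\mathbb B_t\to\Sigma$ with $G(0)=x$ and
$\frac12|\xi-\xi'|\le d(G(\xi),G(\xi'))\le2|\xi-\xi'|$. It is a
diffeomorphism onto an open set. Since intrinsic balls are connected,
\begin{equation}\label{eq:rough}
 B(x,s/2)\subset G(\mathbb B_s)\subset B(x,2s)\qquad(0<s\le t).
\end{equation}

\begin{lemma}\label{lem:improve}
Suppose that $B(x_0,20)$ has compact closure, that
$\|\II\|_{L^n(B(x_0,20))}\le\delta$, and that every point of $B(x_0,12)$ has
a rough chart of radius $1$. If $\delta>0$ is small enough, then $x_0$ has a
rough chart of radius $3$ satisfying \eqref{eq:chart}.
\end{lemma}

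\begin{proof}
Let $\sigma$ be the normalization of $|\II|^ndV$ on $B(x_0,20)$. If this
measure vanishes, take the Dirac mass at $x_0$. Put $T=\frac12$ and
\[
 a(x,t):=\delta M(x,t)^{1/n}\le\delta,\qquad x\in B(x_0,12),\quad0<t\le T .
\]
Since $M(x,t)\ge t/33$, we have $\delta t\le Ca(x,t)$.

\medskip\noindent\emph{Step 1: tangent planes at scale $t$.}
Let $P(x)$ be the orthogonal projection of $\R^N$ onto $D\Psi(T_x\Sigma)$.
Then $|DP|\le C|\II|$. By \eqref{eq:rough}, the balls $B(x,t)$ have volume
comparable to $t^n$. The Euclidean Poincar\'e inequality on $\mathbb B_{2t}$,
used in the rough chart at $x$, and \eqref{eq:mass} give
\[
 \osc(P;B(x,t))\le C\|\II\|_{L^n(B(x,4t))}\le Ca(x,t).
\]
Let $P_t(x)$ be the mean of $P$ with weight $\chi(d(x,\cdot)/t)$. It lies
within $C\delta$ of the compact manifold of orthogonal projections of rank
$n$. Let $\Pi(x,t)$ be the nearest such projection. Applying $t\partial_t$,
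$tD_x$, or both to the normalized weight produces a kernel with integral
zero, size at most $Ct^{-n}$, and support in $\overline{B(x,t)}$. The
oscillation bound and the chain rule therefore give
\begin{equation}\label{eq:Pi}
 t|\partial_t\Pi|+t|D_x\Pi|+t^2|D_x\partial_t\Pi|\le Ca(x,t).
\end{equation}
Also $\Pi(\cdot,t)\to P$ uniformly on $B(x_0,12)$ as $t\to0$.

\medskip\noindent\emph{Step 2: transport of a coframe across scales.}
We construct $n\times N$ matrices $E(x,t)$ with
\begin{equation}\label{eq:frame}
 EE^{\mathsf T}=I_n,\qquad E^{\mathsf T}E=\Pi .
\end{equation}
By \eqref{eq:Pi}, $\Pi(\cdot,T)$ stays within $C\delta$ of $\Pi(x_0,T)$. We
can thus choose $E(x,T)$ as a smooth function of $\Pi(x,T)$, with
\[
 |E(x,T)-E_0|+|D_xE(x,T)|\le C\delta,\qquad E_0:=E(x_0,T).
\]
For $t<T$, solve the parallel transport equation
\[
 \partial_tE=E\Omega,\qquad
 \Omega:=\Pi\,\partial_t\Pi-(\partial_t\Pi)\Pi .
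\]
The matrix $\Omega$ is skew, so $EE^{\mathsf T}$ is constant in $t$. Both
$E^{\mathsf T}E$ and $\Pi$ solve $\partial_tX=X\Omega-\Omega X$; for $\Pi$
this follows by differentiating $\Pi^2=\Pi$. This proves \eqref{eq:frame}.

Differentiate the equation in $x$. The term $(D_xE)\Omega$ does not change
Hilbert--Schmidt norms. By \eqref{eq:mass},
$a(x,s)\le(s/t)^{1/n}a(x,t)$ for $s\ge t$. Since $n\ge2$, we obtain
\begin{equation}\label{eq:DE}
 t|D_xE(x,t)|\le C\delta t+Ct\int_t^Ta(x,s)\,\frac{ds}{s^2}\le Ca(x,t).
\end{equation}
Hence $q:=-t\partial_tE=-tE\Omega$ satisfies
$|q|+t|D_xq|\le C\delta M^{1/n}$.

\medskip\noindent\emph{Step 3: the coordinate map.}
On $B(x_0,12)$, define
\[
 F_t:=E_0\Psi+\int_t^Tq(\cdot,s)Y(\cdot,s)\,\frac{ds}s .
\]
Proposition~\ref{prop:primitive} and the bound $|Y(\cdot,s)|\le s$ give
\begin{equation}\label{eq:Ft}
 |DF_t-E(\cdot,t)D\Psi|\le C\delta,\qquad
 |F_t-F_{t'}|\le C\delta t\quad(0<t'<t).
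\end{equation}
Fix $t_0\in(0,T)$ with $|\Pi(\cdot,t_0)-P|\le\delta$. The field
$E(\cdot,t_0)D\Psi$ is continuous, and by \eqref{eq:frame} its singular
values lie in $[1-\delta,1]$. Mollifying $F_{t_0}$ in local coordinates,
with a partition of unity, gives a smooth map $F$ such that
\begin{equation}\label{eq:F}
 |DF-E(\cdot,t_0)D\Psi|\le C\delta,\qquad|F-F_{t_0}|\le\delta t_0 .
\end{equation}
Thus $F$ is a local diffeomorphism whose singular values are within
$C\delta$ of $1$. Every segment of length less than $3$ starting at $F(x_0)$
lifts to a curve starting at $x_0$. Indeed, a partial lift has length less
than $4$, so it stays in a compact subset of the domain. These lifts define
a smooth map $G:\mathbb B_3\to B(x_0,4)$ with $G(0)=x_0$ and
$F(G(\xi))=F(x_0)+\xi$. Since $|DG|\le1+C\delta$, the upper bound in
\eqref{eq:chart} follows.

\medskip\noindent\emph{Step 4: comparison with chords.}
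Let $x,y\in B(x_0,4)$ and $\ell=d(x,y)>0$. A minimizing geodesic joins them
inside $B(x_0,8)$. Suppose first that $\ell\ge t_0$, and take
$t=\min\{\ell,T\}$. Then $\ell\le16t$, so \eqref{eq:DE} gives
$|E(\cdot,t)-E(x,t)|\le C\delta$ near the geodesic. By \eqref{eq:Ft}, the
map $F_t-E(x,t)\Psi$ has differential at most $C\delta$ there. Since
$|F-F_t|\le C\delta\ell$, we obtain
\[
 |F(x)-F(y)|\le|\Psi(x)-\Psi(y)|+C\delta\ell .
\]
If $\ell<t_0$, the same argument applies directly to $F-E(x,t_0)\Psi$, by
\eqref{eq:F}. Taking $x=G(\xi)$ and $y=G(\xi')$ proves the lower bound in
\eqref{eq:chart}.
\end{proof}

\subsection{Charts of definite size and Sobolev graphs}

\begin{proof}[Proof of Theorem~\ref{thm:charts}]
For $x\in B(x_0,R)$, let $\tau(x)$ be the supremum of the radii of rough
charts at $x$. Put
\[
 \ell(x):=R-d(x,x_0),\qquad m:=\inf_{x\in B(x_0,R)}\frac{\tau(x)}{\ell(x)} .
\]
Normal coordinates and compactness give $m>0$. Let $0<s<m$ with
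$s\le\frac1{100}$, fix $x$, and set $t=s\ell(x)/2$. Then
$B(x,20t)\subset B(x_0,R)$, and every $y\in B(x,12t)$ satisfies
$\tau(y)>s\ell(y)\ge t$. The $L^n$ norm of $\II$ is scale invariant. So
Lemma~\ref{lem:improve}, rescaled by $t$, gives a chart of radius $3t$ at
$x$ satisfying \eqref{eq:chart}. Since $x$ was arbitrary, $m\ge\frac32s$.

If $m\le\frac1{100}$, letting $s\uparrow m$ gives a contradiction. We may
therefore take $s=\frac1{100}$ and $x=x_0$. Restrict the resulting chart to
$\mathbb B_{R/100}$. The assertion about its image is \eqref{eq:rough}.
\end{proof}

\begin{corollary}\label{cor:graphs}
Let $0<\delta\le\delta_0$.
\begin{enumerate}
\item If $\Sigma$ is complete and $\|\II\|_{L^n(\Sigma)}\le\delta$, then
$\Psi$ is an embedding, and $\Psi(\Sigma)$ is the image of a
$(1+C\delta)$-bi-Lipschitz embedding of $\R^n$.
\item The graph of a function $\psi\in W^{2,n}_{\rm loc}(\R^n)$ with
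$\|D^2\psi\|_{L^n(\R^n)}\le\delta$ is the image of such an embedding.
\item The graph of any real-valued $W^{2,n}_{\rm loc}$ function on an open
subset of $\R^n$ is locally bi-Lipschitz equivalent to $\R^n$, with
constants arbitrarily close to $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $R\to\infty$ in Theorem~\ref{thm:charts}. The Arzel\`a--Ascoli theorem
gives a map $G:\R^n\to\Sigma$ satisfying \eqref{eq:chart}. Its image is
closed, and it is open by invariance of domain. This proves the first
assertion.

For a smooth graph, put $W=(1+|\nabla\psi|^2)^{1/2}$. Then
$|\II|\le W^{-1}|D^2\psi|$ and $dV=W\,dx$, so
$\|\II\|_{L^n}\le\|D^2\psi\|_{L^n}$. Apply the first assertion to
mollifications $\psi_j$ of $\psi$, with parametrizations sending $0$ to
$(0,\psi_j(0))$. We have $\psi_j\to\psi$ locally uniformly, and a subsequence
of the parametrizations converges to a bi-Lipschitz map into the graph of
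$\psi$. The limit is onto, because the preimages of $(x,\psi_j(x))$ stay
bounded for each $x$.

For the last assertion, fix a point $x_0$ and a small radius $t$. Let
$\psi_0$ be the affine function such that $\psi-\psi_0$ and its gradient
have mean zero on $B(x_0,t)$. The function
$\psi_0+\chi(|\cdot-x_0|/t)(\psi-\psi_0)$ agrees with $\psi$ near $x_0$. By
Poincar\'e's inequality, its Hessian has $L^n$ norm at most
$C\|D^2\psi\|_{L^n(B(x_0,t))}$, which tends to zero with $t$.
\end{proof}

We end with a standard radial example, which shows that the hypotheses of
Corollary~\ref{cor:Q} are sharp. For even $n$ and $\alpha\le1$, the metric
\[
 g_\alpha=(1+|x|^2)^{-\alpha}|dx|^2
\]
is normal, and $\mu$ is $\alpha$ times the normalized spherical measure.
For $\alpha<1$ it is asymptotic to a cone with volume ratio
$(1-\alpha)^{n-1}$. This ratio tends to zero as $\alpha\uparrow1$ and to
infinity as $\alpha\to-\infty$. The bi-Lipschitz constant must therefore
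depend on both the positive and the negative mass. At $\alpha=1$ the end is
cylindrical and volume grows linearly, so no bi-Lipschitz map onto $\R^n$
exists.

\section*{Statements and Declarations}

\subsection*{Data availability}
This work uses no data.

\subsection*{Use of artificial intelligence}
The arguments and the text were produced by an AI system.

\end{document}
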